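\documentclass[11pt]{amsart}
\usepackage{amssymb,a4wide}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Cutoff for a gas of interacting Brownian particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $\lfloor\rho L^d\rfloor$ Brownian particles on a $d$-dimensional torus of side $L$, interacting through a finite-range potential with bounded local energy, such as that of the Widom--Rowlinson fluid. The potential need be neither convex nor small. We use relative entropy estimates and a log-Sobolev inequality to show that, at every sufficiently small fixed density $\rho$, the worst-case total variation distance to equilibrium has a cutoff at time $dL^2\log L/(8\pi^2P'(\rho))$, where $P$ is the equilibrium pressure. The window is at most of order $L^2\log\log L$.
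\end{abstract}

\maketitle

\section{Introduction}

The spectral gap of a reversible Markov process gives the rate at which it eventually approaches equilibrium. For a system with many degrees of freedom, this rate does not say when equilibrium is reached. One studies instead the \emph{mixing time}, at which the total variation distance to equilibrium falls below a given level, as a function of the size of the system. In many examples the distance drops from $1$ to $0$ within a negligible fraction of the mixing time. This is the \emph{cutoff phenomenon} of Aldous and Diaconis \cite{AD}. Peres predicted that it occurs whenever the product of the gap and the mixing time diverges. The prediction is false in general but is expected to hold for natural models; see \cite{PS} for a recent account.

In this article we prove it for a fluid. We place $N$ indistinguishable particles on a torus of side $L$ and let them follow the overdamped Langevin dynamics of a short-range energy $H$. The density $\rho$ is fixed and $L\to\infty$. Systems of this kind are the basic stochastic models of colloidal suspensions. Their density fluctuations \cite{Spohn} and their hydrodynamic limit \cite{Varadhan} have been studied for a long time, and the macroscopic equation is $\partial_tu=\Delta P(u)$, where $P$ is the pressure.

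Sharp mixing results for diffusive conservative systems have mostly concerned the exclusion process. Cutoff was proved by Lacoin \cite{Lacoin} in dimension one, by Gon\c calves, Jara, Marinho and Menezes \cite{GJMM} for product initial laws in the presence of reservoirs, and recently by Hermon, Kozma and Salez \cite{HKS} in every dimension. For that process the density modes are exact eigenfunctions, and the mixing time is that of independent particles. The convex interfaces of \cite{CLL} also have explicit eigenfunctions, and they are monotone. Our gas has neither property. For diffusions, Salez \cite{Salez} proved the prediction of Peres under non-negative curvature; see also \cite{BCL,CF} for log-concave gases. A non-constant energy on a torus is never convex, and we do not know how to verify here the more general criteria of \cite{Pedrotti,PS}. As far as we know, cutoff has not been established for any continuum gas with short-range interaction at positive density.

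We will show that, for small $\rho$, cutoff takes place at time
\begin{equation}\label{tL}
t_L:=\frac{d\,L^2\log L}{8\pi^2P'(\rho)} .
\end{equation}
The heuristics are simple. The slowest mode of the linearized macroscopic equation decays at rate $\lambda=4\pi^2P'(\rho)/L^2$. It starts at order $1$ and is lost in the thermal noise at order $N^{-1/2}$, which takes a time $(\log N)/2\lambda$. There are two difficulties. The linearized equation must be justified down to the noise level, over a diverging number of diffusive time units. One must also show that nothing but the density modes remembers the initial state.

As in \cite{GJMM}, we close a differential inequality for a relative entropy, in the manner of Yau \cite{Yau}, with a diffusive log-Sobolev inequality for inhomogeneous reference measures. Our reference measures are random. They are obtained by conditioning the Gibbs measure on noisy observations of the positions, and their log-Sobolev constant improves with the precision of the observation. With a fixed precision, this shows that the entropy is controlled by finitely many density modes and a small multiple of the entropy production. With a polylogarithmic precision, it gives a quantitative Boltzmann--Gibbs principle for these modes. The two estimates produce a Lyapunov function which decays at the sharp rate. The splitting of the entropy is in the spirit of the two-scale method of \cite{GOVW}. The log-Sobolev inequality rests on approximate tensorization of entropy, as in \cite{Marton}; a related spectral gap estimate in the continuum is in \cite{BCDP}. The lower bound is a version of Wilson's method \cite{Wilson}.

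We assume that the energy per unit volume is bounded. This covers the Widom--Rowlinson fluid at any temperature, and pair potentials once they are truncated on crowded configurations. It does not cover untruncated pair potentials, for which the theorem can fail (Remark \ref{rpair}). We do not identify a limit profile, and we do not expect our bound on the window to be optimal.

The article is organized as follows. Section \ref{s2} defines the model and states the result. In Section \ref{s3} we deduce it from three estimates, which are proved in Sections \ref{s4}, \ref{s5} and \ref{s6}. The appendix contains the equilibrium bounds used throughout.

\section{Notation and main results}\label{s2}

Fix $d\ge1$ and let $\T:=\R^d/L\Z^d$. A \emph{configuration} is a finite sum $\eta=\sum_i\delta_{x_i}$ of Dirac masses, and $\tau_y\eta:=\sum_i\delta_{x_i-y}$. We write $B(x,r)$ for closed balls, $B_r:=B(0,r)$, and $|\cdot|$ for volume. Let $U$ be a real function of configurations in $\R^d$ such that, for some $A<\infty$:
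\begin{itemize}
\item[(U1)] $U(\varnothing)=0$, $|U|\le A$, and $U(\eta)$ depends only on the restriction of $\eta$ to $B_1$;
\item[(U2)] $|U(\sum_i\delta_{x_i})-U(\sum_i\delta_{y_i})|\le A\max_i|x_i-y_i|$.
\end{itemize}
The energy of a configuration in $\T$ is
\[
H(\eta):=\int_\T U(\tau_y\eta)\,dy .
\]
Fix $\rho>0$ and let $N:=\lfloor\rho L^d\rfloor$. We also regard $H$ as a Lipschitz function on $\T^N$; each gradient $\nabla_iH$ is bounded by $A|B_1|$. The dynamics is the weak solution of
\[
dX_i=-\nabla_iH(X)\,dt+\sqrt2\,d\mathbf B_i,\qquad 1\le i\le N,
\]
where the $\mathbf B_i$ are independent Brownian motions. Its generator $\cL=\sum_i(\Delta_i-\nabla_iH\cdot\nabla_i)$ is reversible for the Gibbs measure $\mu(dx)\propto e^{-H(x)}dx$. Let $D_L(t)$ be the supremum, over all initial configurations, of the total variation distance between the law of $\sum_i\delta_{X_i(t)}$ and the law of $\sum_i\delta_{x_i}$ under $\mu$.

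The pressure is defined as usual. Let
\[
p(h):=\lim_{L\to\infty}L^{-d}\log\sum_{n\ge0}\frac{e^{hn}}{n!}\int_{\T^n}e^{-H}dx .
\]
We check in Section \ref{s6} that the limit exists and that, for small $\rho$, there is a unique $h$ with $p'(h)=\rho$. We set $P(\rho):=p(h)$. Our main result is the following.

\begin{theorem}\label{t1}
There exists $\rho_0=\rho_0(d,A)>0$ with the following property. Let $U$ satisfy \textup{(U1)} and \textup{(U2)}, let $0<\rho<\rho_0$, and define $t_L$ by \eqref{tL}. Then $P'(\rho)>0$, and there is a constant $C$ such that, for all large $L$,
\[
D_L\big(t_L-CL^2\log\log L\big)\ge1-\frac{C}{\log L},\qquad
D_L\big(t_L+CL^2\log\log L\big)\le\frac{1}{\log L}.
\]
\end{theorem}

\begin{remark}[Examples]
Let $\eta^r$ be the union of the balls of radius $r\le\frac12$ centred at the particles. The Widom--Rowlinson energy \cite{WR} is $H=\beta|\eta^r|$, and it corresponds to $U=\beta|\eta^r\cap B_{1/2}|/|B_{1/2}|$. Here $\beta\in\R$ is arbitrary. Voronoi cells are star-shaped about their centres, so $|\eta^{r+s}|\le(1+s/r)^d|\eta^r|$. Applied to the particles in $B_2$, this gives (U2).

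Next let $\varphi$ be an even Lipschitz function and $\zeta$ a Lipschitz probability density, both supported in $B_{1/4}$. Let $r_q(\eta)$ be the distance from the origin to the $q$-th nearest particle, and let $\chi$ be Lipschitz, with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty]$. Then $U=\chi(r_q)\sum_{i<j}\varphi(x_i-x_j)\zeta(\frac{x_i+x_j}2)$ satisfies (U1) and (U2). The resulting $H$ equals $\sum_{i<j}\varphi(x_i-x_j)$ whenever no unit ball contains $q$ particles.
\end{remark}

\begin{remark}\label{rpair}
The truncation cannot simply be dropped. Let $H=\sum_{i<j}\varphi(x_i-x_j)$, where $\varphi\ge0$ is even, smooth and compactly supported, with $\nabla^2\varphi\ge c>0$ on some ball $B_r$. Start all particles at one point. While the configuration has diameter less than $r$, the drift $b$ of $Z=X_i-X_j$ satisfies $b\cdot Z\le-cN|Z|^2$, so that $\cL e^{cN|Z|^2/8}\le CN$. Hence the diameter reaches $r$ before time $t$ with probability at most $N^2(1+CNt)e^{-cNr^2/8}$. Configurations of diameter less than $r$ have vanishing equilibrium probability. The mixing time is therefore exponential in $N$ at every density.
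\end{remark}

From now on $\rho$ is small in terms of $d$ and $A$, and $L$ is large. The constants $c,C>0$ change from line to line and never depend on $L$. In Section \ref{s4} and in the appendix they depend only on $d$ and $A$.

\section{Proof of Theorem \ref{t1}}\label{s3}

For a density $f$ with respect to $\mu$, we write $\E_f$ for expectation under $f\mu$, and
\[
\Ent(f):=\int f\log f\,d\mu,\qquad \Ent_2(f):=\log\int f^2d\mu,\qquad I(f):=\int\frac{|\nabla f|^2}{f}\,d\mu .
\]
By Jensen's inequality, $\Ent\le\Ent_2$. All densities below are bounded and satisfy $I(f)<\infty$. We let $f_t$ be the density at time $t$ of the process started from $f_0\mu$. Since $\cL$ is uniformly elliptic on a compact manifold, the law at any positive time has a continuous positive density, and
\[
\tfrac{d}{dt}\Ent(f_t)=-I(f_t),\qquad \tfrac d{dt}\int f_t^2d\mu=-2\int|\nabla f_t|^2d\mu .
\]
We call $f$ \emph{symmetric} if it is invariant under permutations of the particles.

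For $k\in\Z^d\setminus\{0\}$ let $\kappa:=2\pi k/L$, and define
\[
F_k:=\frac1{\sqrt N}\sum_{j=1}^Ne^{\mathrm i\kappa\cdot x_j},\qquad S(k):=\E_\mu|F_k|^2,\qquad \lambda_k:=\frac{|\kappa|^2}{S(k)},\qquad R_k:=\frac{\cL F_k}{\lambda_k}+F_k .
\]
Thus $\cL F_k=-\lambda_kF_k+\lambda_kR_k$, and $R_k$ measures the failure of $F_k$ to be an eigenfunction. The first estimate identifies the rates $\lambda_k$.

\begin{theorem}\label{t2}
We have $P'(\rho)>0$ and $c\le S(k)\le C$ for all $k\neq0$. For each fixed $k\ne0$, $S(k)=1/P'(\rho)+O(L^{-1/12})$.
\end{theorem}

It follows that $\lambda:=\min_k\lambda_k$ is attained at some $k$ with $|k|=1$, and that
\begin{equation}\label{tstar}
\lambda=\frac{4\pi^2P'(\rho)}{L^2}\big(1+O(L^{-1/12})\big),\qquad t_*:=\frac{\log N}{2\lambda}=t_L+O(L^2).
\end{equation}
The second estimate is a log-Sobolev inequality of the right order.

\begin{theorem}\label{t3}
For every density $f$, $\Ent(f)\le CL^2I(f)$.
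\end{theorem}

The third gives the sharp rate of decay, once the entropy per particle is small. Set
\begin{equation}\label{par}
\delta:=\frac1{\log L},\qquad M_*:=\big(\lceil\delta^{-4}\rceil+1\big)^d,\qquad \eps:=\delta^4M_*^{-14}.
\end{equation}
The numbers $\delta^{-1}$, $M_*$ and $\eps^{-1}$ are bounded by powers of $\log L$.

\begin{theorem}\label{t4}
Let $f_0$ be symmetric, continuous and positive, with $\Ent_2(f_0)\le\eps N$. For $0<t\le t_*$ and $k\ne0$,
\begin{align}
\E_{f_t}|R_k|^2&\le C\big(\delta^4L^2I(f_t)+M_*\big),\label{e1}\\
\Ent(f_t)&\le C\big(\delta^{-1}\eps Ne^{-2\lambda t}+\delta^{-2}M_*\big).\label{e2}
\end{align}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t1}]
\emph{Upper bound.} Fix an initial configuration. By Girsanov's formula, the law of $X(1)$ has a density of second moment at most $e^{CN}$ with respect to the law of free particles at time $1$. The latter has Lebesgue density at most $C^N$, while that of $\mu$ is at least $(CL^d)^{-N}$. Hence the symmetrized density $f_1$ of $X(1)$ satisfies $\Ent_2(f_1)\le CN\log L$.

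As in \cite{VW}, the log-Sobolev inequality makes $\Ent_2$ decay. Indeed, put $g=f_t^2/\int f_t^2d\mu$. Then $\Ent(g)\ge\Ent_2(f_t)$ by Jensen's inequality, so Theorem \ref{t3} gives
\[
\tfrac d{dt}\Ent_2(f_t)=-\tfrac12I(g)\le-cL^{-2}\Ent_2(f_t).
\]
After a time $CL^2\log\log L$ we have $\Ent_2\le\eps N$. By \eqref{e2}, after a further time $t_*$ the entropy is at most $C\delta^{-2}M_*$. By Theorem \ref{t3}, after a further time $CL^2\log\log L$ it is at most $\delta^2$. Pinsker's inequality and \eqref{tstar} conclude.

\emph{Lower bound.} Take $k$ with $\lambda_k=\lambda$, and let $F:=\Re F_k$. By translation invariance, $\E_\mu F=0$ and $\E_\mu F^2=S(k)/2$. Let $f_0\propto\exp(c_0\sqrt{\eps N}F)$. By Lemma \ref{lA2}(i) and Theorem \ref{t2}, for a small constant $c_0$,
\begin{equation}\label{init}
\Ent_2(f_0)\le\eps N,\qquad \E_{f_0}F\ge c_1\sqrt{\eps N},\qquad \Var_{f_0}(F)\le C,
\end{equation}
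with $c_1>0$. Start the process from $f_0\mu$ and define $t$ by $e^{2\lambda t}=\delta^2\eps N/M_*$. Then $t_*-CL^2\log\log L\le t\le t_*$. By It\^o's formula,
\[
e^{\lambda t}F(X(t))=F(X(0))+\int_0^t\lambda e^{\lambda u}\Re R_k(X(u))\,du+\mathcal M_t,
\]
where $\mathcal M$ is a martingale. Since $|\nabla F|^2\le|\kappa|^2\le C\lambda$, we have $\E\mathcal M_t^2\le Ce^{2\lambda t}\le C\delta\eps N$.

Note that $\lambda t\le C/\delta$. An integration by parts and \eqref{e2} give
\[
\int_0^te^{2\lambda u}I(f_u)\,du\le\Ent(f_0)+2\lambda\int_0^te^{2\lambda u}\Ent(f_u)\,du\le C\delta^{-2}\eps N .
\]
By Cauchy--Schwarz and \eqref{e1}, the second moment of the integral in It\^o's formula is at most
\[
\lambda t\int_0^t\lambda e^{2\lambda u}\,\E_{f_u}|R_k|^2du\le\frac C\delta\big(\delta^2\eps N+M_*e^{2\lambda t}\big)\le C\delta\eps N .
\]
Together with \eqref{init} and Chebyshev's inequality, these bounds show that
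\[
F(X(t))\ge\tfrac12c_1\sqrt{\eps N}\,e^{-\lambda t}=\tfrac12c_1\delta^{-1}\sqrt{M_*}
\]
with probability at least $1-C\delta$. Under $\mu$ this event has probability at most $C\delta^2$. Since $F$ is symmetric and the total variation distance is convex, $D_L(t)\ge1-C\delta$. As $D_L$ is non-increasing, the proof is complete.
\end{proof}

\section{The log-Sobolev inequality}\label{s4}

We prove Theorem \ref{t3} as a consequence of an inequality for a family of conditioned measures.

Let $m$ be an integer, with $m=0$ or $m\ge2$. Let $\Lambda_m\subset\T$ be the grid of mesh $L/(m+1)$. It has $M:=(m+1)^d$ points, and we always assume that $M\le\sqrt N/2$. For $z\in\Lambda_m$ define
\[
w_z(x):=\prod_{a=1}^dc_m\cos^{2m}\Big(\frac{\pi(x^a-z^a)}L\Big),\qquad \nu_z(dx):=\frac M{L^d}\,w_z(x)\,dx,
\]
where $c_m$ is chosen so that $\nu_z$ is a probability measure. The function $w_z$ is a trigonometric polynomial with frequencies $|k|_\infty\le m$, and summing over the grid cancels all the non-zero ones. Hence $\sum_zw_z=1$. On the cube $z+(-\frac L2,\frac L2)^d$, the Hessian of $-\log w_z$ is at least $2m\pi^2/L^2$. So $\nu_z$ satisfies a log-Sobolev inequality with constant $CL^2/(m+1)$, by the Bakry--\'Emery criterion if $m\ge2$, and because $\nu_z$ is uniform if $m=0$; see \cite[Chapter 5]{BGL}.

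Given the positions, we give the particles independent \emph{labels} $Y_i\in\Lambda_m$, where $Y_i=z$ with probability $w_z(x_i)$. We keep the notation $\mu$ and $f\mu$ for the joint laws of positions and labels. The conditional law of the positions given $Y$ under $\mu$ is
\[
\mu^Y(dx)\propto e^{-H(x)}\prod_i\nu_{Y_i}(dx_i).
\]
Let $n_z$ be the number of labels equal to $z$, and let
\[
V:=\sum_{z\in\Lambda_m}\Big|n_z-\frac NM\Big| .
\]
We say that $Y$, or $n=(n_z)$, is \emph{good} if $V\le N/M$. In that case $n_z\le2N/M$ for all $z$, and $\sum_i\nu_{Y_i}\le2\rho\,dx$. We write $\Ent^Y$ and $I^Y$ for the functionals $\Ent$ and $I$ with $\mu^Y$ in place of $\mu$.

\begin{theorem}\label{t5}
If $Y$ is good, then for every density $f$ with respect to $\mu^Y$,
\[
\Ent^Y(f)\le\frac{CL^2}{m+1}\,I^Y(f)+\frac M3 .
\]
For arbitrary $Y$ the same bound holds with $CN$ in place of $M/3$.
\end{theorem}

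\begin{proof}
Write $\pi:=f\mu^Y$, $\nu_i:=\nu_{Y_i}$, $\eta:=\sum_i\delta_{x_i}$, and
\[
\gamma_x(\eta):=e^{H(\eta)-H(\eta+\delta_x)},\qquad \Gamma_z(\eta):=\int\gamma_x(\eta)\,\nu_z(dx).
\]
With $K:=2A|B_1|+1$, we have $e^{-K}\le\gamma_x\le e^K$, and $\gamma_x$ depends only on the particles in $B(x,2)$. Under $\mu^Y$, the law of $x_i$ given the other particles is $q_i\nu_i$, where
\[
q_i(x):=\frac{\gamma_x(\eta-\delta_{x_i})}{\Gamma_{Y_i}(\eta-\delta_{x_i})}\in[e^{-2K},e^{2K}].
\]
Let $\cE_i$ be the $\pi$-average of the relative entropy, with respect to $q_i\nu_i$, of the corresponding conditional law under $\pi$. By the Holley--Stroock perturbation lemma \cite[Chapter 5]{BGL}, $\sum_i\cE_i\le CL^2I^Y(f)/(m+1)$.

For arbitrary $Y$, we compare $\mu^Y$ with $\bigotimes_i\nu_i$, use the tensorization of entropy for this product measure, and compare $\nu_i$ with $q_i\nu_i$. Since $|H|\le KN$, this gives $\Ent^Y(f)\le\sum_i\cE_i+4KN$. It remains to show that, for good $Y$,
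\begin{equation}\label{AT}
\Ent^Y(f)\le3\sum_i\cE_i+\frac M3 .
\end{equation}

\emph{Step 1.} Fix $J\subset\{1,\dots,N\}$ and the positions of the particles outside $J$. Let $\pi'$ and $\mu'$ be the resulting conditional laws under $\pi$ and $\mu^Y$, and let $\mathsf h$ be the relative entropy of $\pi'$ with respect to $\mu'$. For $i\in J$ put $\bar q_i:=\E_{\mu'}q_i$ and $\tilde q_i:=\E_{\pi'}q_i$. The law of $x_i$ under $\mu'$ is $\bar q_i\nu_i$. Let $\mathsf h_i$ and $\tilde{\mathsf h}_i$ be the relative entropies of the law of $x_i$ under $\pi'$ with respect to $\bar q_i\nu_i$ and $\tilde q_i\nu_i$. The entropy inequality, applied to $\log(\tilde q_i/\bar q_i)$, gives
\begin{equation}\label{step1}
\mathsf h_i\le2\tilde{\mathsf h}_i+\log\int\frac{\tilde q_i^2}{\bar q_i}\,d\nu_i\le2\tilde{\mathsf h}_i+e^{2K}\int(\tilde q_i-\bar q_i)^2d\nu_i .
\end{equation}
By the joint convexity of relative entropy, the $\pi$-average of $\tilde{\mathsf h}_i$ is at most $\cE_i$.

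\emph{Step 2.} We estimate the last term, summed over $i\in J$. Let $\bar\Gamma_z:=\E_{\mu'}\Gamma_z$ and $\zeta(x):=\E_{\pi'}\gamma_x-\E_{\mu'}\gamma_x$. If $Y_i=z$, then, since $\nu_z\le ML^{-d}dx$,
\[
\Big|q_i(x)-\frac{\gamma_x(\eta)}{\bar\Gamma_z}\Big|\le C\Big(\mathbf 1_{\{|x-x_i|\le2\}}+\frac M{L^d}+|\Gamma_z(\eta)-\bar\Gamma_z|\Big).
\]
Consequently,
\[
\int(\tilde q_i-\bar q_i)^2d\nu_z\le C\Big(\int\zeta^2d\nu_z+\frac M{L^d}+(\E_{\pi'}+\E_{\mu'})(\Gamma_z-\bar\Gamma_z)^2\Big).
\]
Define $\theta(J):=ML^{-d}\max_z\#\{i\in J:Y_i=z\}$ and $\Theta_z:=(L^d/M)^{1/2}(\Gamma_z-\bar\Gamma_z)$. Summing over $i$ and using $\sum_zw_z=1$, we get
\[
\sum_{i\in J}\int(\tilde q_i-\bar q_i)^2d\nu_i\le C\theta(J)\Big(\|\zeta\|_{L^2(\T)}^2+M+(\E_{\pi'}+\E_{\mu'})|\Theta|^2\Big).
\]
Lemma \ref{lA2}(ii), with $b$ a small multiple of $\zeta$, and the entropy inequality give $\|\zeta\|_{L^2}^2\le C\mathsf h$. For $s\in\R^{\Lambda_m}$, the function $b=(M/L^d)^{1/2}\sum_zs_zw_z$ satisfies $\|b\|_{L^2}\le|s|$ by Jensen's inequality. So the same lemma gives $\E_{\mu'}e^{s\cdot\Theta}\le e^{C|s|^2}$. Integrating $s$ against a Gaussian measure of small variance yields $\E_{\mu'}e^{c|\Theta|^2}\le e^M$. By the entropy inequality, $(\E_{\pi'}+\E_{\mu'})|\Theta|^2\le C(\mathsf h+M)$.

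The $\pi$-average of $\mathsf h$ is at most $\Ent^Y(f)$. Writing $\mathsf h_i(J)$ for the $\pi$-average of $\mathsf h_i$, we conclude from \eqref{step1} that
\begin{equation}\label{step2}
\sum_{i\in J}\mathsf h_i(J)\le2\sum_{i\in J}\cE_i+C\theta(J)\big(\Ent^Y(f)+M\big).
\end{equation}

\emph{Step 3.} Reveal the particles at independent uniform times in $[0,1]$, and let $J_s$ be the set of those not yet revealed at time $s$. The chain rule for entropy, averaged over the order of the particles, reads
\[
\Ent^Y(f)=\int_0^1\E\sum_{i\in J_s}\mathsf h_i(J_s)\,\frac{ds}{1-s}.
\]
The counts in $\theta(J_s)$ are binomial. Their means are at most $2(1-s)N/M$, and their variances sum to at most $(1-s)N$. Hence
\[
\int_0^1\E\,\theta(J_s)\frac{ds}{1-s}\le\frac M{L^d}\int_0^1\Big(\frac{2N}M+\sqrt{\frac N{1-s}}\Big)ds\le3\rho .
\]
By \eqref{step2}, $\Ent^Y(f)\le2\sum_i\cE_i+C\rho(\Ent^Y(f)+M)$, where $C$ depends only on $d$ and $A$. If $C\rho\le\frac14$, this implies \eqref{AT}.
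\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
For $m=0$ we have $\mu^Y=\mu$, and Theorem \ref{t5} reads $\Ent(f)\le CL^2I(f)+\frac13$. If $f$ vanishes outside a set of measure at most $\frac12$, then $\Ent(f)\ge\log2>\frac13$. Therefore $\int g^2d\mu\le CL^2\int|\nabla g|^2d\mu$ for every Lipschitz $g$ that vanishes outside such a set. Applying this to the positive and negative parts of a function minus its median, we obtain a Poincar\'e inequality with constant $CL^2$. Rothaus' lemma $\Ent(g^2)\le\Ent((g-\E_\mu g)^2)+2\Var_\mu(g)$, with $\Ent$ extended homogeneously, then removes the additive constant; see \cite[Section 5.1]{BGL}.
\end{proof}

\section{The relative entropy method}\label{s5}

In this section we prove Theorem \ref{t4}. We use the notions of $r$-local function and of norm $\|\cdot\|$ introduced in the appendix. The first lemma expresses the conservation of momentum.

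\begin{lemma}\label{l1}
The real and imaginary parts of $\sqrt N|\kappa|^{-2}\cL F_k$ and of $\sqrt NR_k$ agree almost everywhere with $4$-local functions of norm at most $C$, uniformly in $k$.
\end{lemma}

\begin{proof}
Let $\phi(x)$ be $\cos(\kappa\cdot x)$ or $\sin(\kappa\cdot x)$, and let $v=\nabla\phi$. Then $\cL\sum_i\phi(x_i)=-|\kappa|^2\sum_i\phi(x_i)-\sum_iv(x_i)\cdot\nabla_iH$. Since $\sum_i(\nabla_iU)(\tau_y\eta)=-\nabla_y[U(\tau_y\eta)]$, an integration by parts in $y$ gives, for almost every $x$,
\[
\sum_iv(x_i)\cdot\nabla_iH=\int_\T\sigma_y\,dy,\qquad
\sigma_y:=\sum_i\big(v(x_i)-v(y)\big)\cdot(\nabla_iU)(\tau_y\eta)+\operatorname{div}v(y)\,U(\tau_y\eta).
\]
We regard $U(\tau_y\eta)$ as a function of the particles in $B(y,2)$, and we replace the sum by $0$ where this function is not differentiable. Then $\sigma_y$ is defined for every configuration and depends only on the particles in $B(y,2)$. By (U1) and (U2), $|\sigma_y|\le3A|\kappa|^2$. This proves the first claim. The second follows because $|\kappa|^2/\lambda_k=S(k)\le C$ by Lemma \ref{lA2}(i).
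\end{proof}

We will use two consequences of a bound $\E_\mu e^{c\Theta^2}\le2$ on a real random variable $\Theta$:
\begin{equation}\label{mom}
\E_f\Theta^2\le C\big(1+\Ent(f)\big),\qquad \E_f\Theta^4\le C\big(1+\Ent(f)\big)\big(1+\Ent_2(f)\big).
\end{equation}
The first is the entropy inequality. For the second, take $t=2\Ent_2(f)/c$ and use
\[
\E_f\Theta^4\le t\,\E_f\Theta^2+e^{\Ent_2(f)/2}\big(\E_\mu\Theta^8\mathbf 1_{\{\Theta^2>t\}}\big)^{1/2}.
\]
These bounds apply to
\[
\widetilde V:=\frac V{M\sqrt N},
\]
with constants independent of $m$. Indeed, each $(n_z-N/M)/\sqrt N$ is sub-Gaussian under $\mu$, by Lemma \ref{lA2}(i) for $\sum_iw_z(x_i)$ and Hoeffding's inequality for the labels given the positions. The variable $\widetilde V$ is the average of their absolute values.

Under $f\mu$, the positions given $Y$ have density $f^Y:=f/\E_\mu[f|Y]$ with respect to $\mu^Y$, and
\begin{equation}\label{fisher}
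\E_f\,I^Y(f^Y)=I(f).
\end{equation}

Our first proposition bounds the entropy in terms of finitely many modes.

\begin{proposition}\label{p1}
Fix $m\ge2$ and let $Q_m(f):=\sum_{0<|k|_\infty\le m}\E_f|F_k|^2$. For every symmetric density $f$,
\[
\Ent(f)\le\frac{CL^2}m\,I(f)+C_m\big(Q_m(f)+\log N\big),
\]
where $C$ does not depend on $m$.
\end{proposition}

\begin{proof}
By the chain rule, $\Ent(f)$ is the sum of $\E_f\Ent^Y(f^Y)$ and the relative entropy of the law of $Y$. If $Y$ is not good, then $N\le M^2V^2/N$. So Theorem \ref{t5} and \eqref{fisher} bound the first term by $CL^2I(f)/m+C_m(1+\E_fV^2/N)$.

The labels are exchangeable under both $f\mu$ and $\mu$. Hence the second term is the relative entropy of the law of $n$, which is at most $\E_f[-\log\mu(n)]$. With the notation of Lemma \ref{lA3},
\[
\mu(n)=\operatorname{Mult}(n)\,Z(n;H)/Z,
\]
where $\operatorname{Mult}$ is the uniform multinomial law and $Z$ is a normalizing constant. The standard lower bound on multinomial probabilities gives $\operatorname{Mult}(n)\ge(N+1)^{-M}e^{-MV^2/N}$.

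By translation invariance, the coefficients $a_z(H)$ in Lemma \ref{lA3} do not depend on $z$. So there is a number $\alpha$ such that $|\log Z(n;H)-\alpha|\le C_m(1+V^2/N)$ for all good $n$. Since $\mu(V\le C_m\sqrt N)\ge\frac12$, it follows that $Z\le C_me^\alpha$. Thus
\[
-\log\mu(n)\le C_m\big(V^2/N+\log N\big)
\]
for good $n$. The same bound holds for the other $n$, because $Z(n;H)/Z\ge e^{-CN}$.

Finally, given the positions, $n_z$ has mean $\sum_iw_z(x_i)$ and variance at most $N$. As $w_z$ has mean $1/M$ and frequencies $|k|_\infty\le m$, we get $\E_fV^2/N\le C_m(1+Q_m(f))$.
\end{proof}

The second proposition is our form of the Boltzmann--Gibbs principle.

\begin{proposition}\label{p2}
For every density $f$, every $k\ne0$ and every $m\ge2$ with $M\le\sqrt N/2$,
\[
\E_f|R_k|^2\le C\Big(\frac{L^2}m\,I(f)+M+\frac{M^{14}}N\big(1+\Ent(f)\big)\big(1+\Ent_2(f)\big)\Big),
\]
where $C$ depends neither on $k$ nor on $m$.
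\end{proposition}

\begin{proof}
Let $G$ be the real or imaginary part of $\sqrt NR_k$. By Lemma \ref{l1} we may multiply $G$ by a constant and assume $\|G\|\le1$. Let $g:=\E_\mu[G|Y]$, which is a function of $n$.

If $Y$ is good, then $(G-g)/\sqrt N$ is sub-Gaussian under $\mu^Y$ by Lemma \ref{lA2}(i). Its second moment under $f^Y\mu^Y$ is therefore at most $C(1+\Ent^Y(f^Y))$. If $Y$ is not good, then $(G-g)^2/N\le4N\le4M^8\widetilde V^4/N$. By Theorem \ref{t5} and \eqref{fisher},
\begin{equation}\label{micro}
\frac1N\E_f(G-g)^2\le C\Big(\frac{L^2}mI(f)+M+\frac{M^8}N\E_f\widetilde V^4\Big).
\end{equation}

We now show that $g$ is small. We have $g=\frac d{ds}\log Z(n;H-sG)|_{s=0}$. By Lemma \ref{lA3} and Cauchy's estimate on the disc $|s|\le\frac12$,
\[
g=\ell+e,\qquad \ell=\alpha+\sum_zb_z\Big(n_z-\frac NM\Big),
\]
with $|\alpha|\le CN$, $|b_z|\le C$, and $|e|\le CM(1+V^2/N)$ for good $n$. For the other $n$ we define $e:=g-\ell$, and then $|e|\le CN\le CM^2V^2/N$. In all cases $|e|\le CM^4(1+\widetilde V^2)$.

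By the choice of $\lambda_k$, $\E_\mu[R_k\overline{F_k}]=-|\kappa|^2/\lambda_k+S(k)=0$. By translation invariance, $R_k$ is also orthogonal to the constants and to every other $F_j$. Since $\E_\mu[n_z|x]$ is a linear combination of these functions, $\E_\mu[g\ell]=\E_\mu[G\ell]=0$. Hence
\begin{equation}\label{orth}
\|\ell\|_{L^2(\mu)}\le\|e\|_{L^2(\mu)}\le CM^4 .
\end{equation}
In particular $|\alpha|=|\E_\mu\ell|\le CM^4$.

To bound the $b_z$ we use the randomness of the labels. Each $x_i$ is uniform under $\mu$, so
\[
\Var_\mu(\ell)\ge\E_\mu\Var(\ell\,|\,x)=\frac N{2L^d}\sum_{z,z'}(b_z-b_{z'})^2\int_\T w_zw_{z'}\,dx .
\]
We have $c_m\ge1/(m+1)$ and $\cos^{2m}(\frac\pi{m+1})\ge\frac1{16}$. Therefore $w_z\ge16^{-d}/M$ on every cell of the grid that has $z$ as a corner. It follows that $L^{-d}\int w_zw_{z'}\ge cM^{-3}$ for neighbouring $z,z'$. Any two points of the grid are joined by a path of at most $M$ steps, so $\Var_\mu(\ell)\ge cNM^{-4}(\osc b)^2$, where $\osc b:=\max b-\min b$. By \eqref{orth}, $\osc b\le CM^6/\sqrt N$. Since $\sum_z(n_z-N/M)=0$, we obtain
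\[
|g|\le|\alpha|+V\osc b+|e|\le CM^7(1+\widetilde V^2).
\]
Combining this with \eqref{micro} and \eqref{mom} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Since $\Ent_2(f_t)$ is non-increasing, it stays below $\eps N$. Apply Proposition \ref{p2} with $m=\lceil\delta^{-4}\rceil$. By \eqref{par}, its last term is at most $2\delta^4(1+\Ent(f_t))$, and Theorem \ref{t3} gives \eqref{e1}.

Next we choose a fixed $m$, large enough that Proposition \ref{p1} and \eqref{tstar} yield
\begin{equation}\label{slave}
4\lambda\Ent(f_t)\le I(f_t)+C\lambda(Q_t+\log N),\qquad Q_t:=Q_m(f_t).
\end{equation}
By It\^o's formula,
\begin{align*}
\tfrac d{dt}\E_{f_t}|F_k|^2&=-2\lambda_k\E_{f_t}|F_k|^2+2\lambda_k\Re\E_{f_t}\big[\overline{F_k}R_k\big]+2|\kappa|^2\\
&\le-(2-\delta)\lambda_k\E_{f_t}|F_k|^2+\delta^{-1}\lambda_k\E_{f_t}|R_k|^2+2|\kappa|^2 .
\end{align*}
For the finitely many $k$ in $Q_t$ we have $\lambda\le\lambda_k\le C\lambda\le CL^{-2}$. So \eqref{e1} implies
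\[
\tfrac d{dt}Q_t\le-(2-\delta)\lambda Q_t+C\delta^3I(f_t)+C\lambda M_*/\delta .
\]
Consider the Lyapunov function $\Phi_t:=Q_t+\delta\Ent(f_t)$. For large $L$, half of the dissipation $\delta I(f_t)$ absorbs the term $C\delta^3I(f_t)$. We bound the other half from below by \eqref{slave}. Since $\delta\log N\le C$, this gives
\[
\tfrac d{dt}\Phi_t\le-(2-C\delta)\lambda\Phi_t+C\lambda M_*/\delta .
\]
By Lemma \ref{lA2}(i) and \eqref{mom}, $\Phi_0\le C\eps N$. Moreover $\delta\lambda t_*\le C$. Gronwall's inequality therefore gives $\Phi_t\le C(\eps Ne^{-2\lambda t}+M_*/\delta)$ for $t\le t_*$, and \eqref{e2} follows.
\end{proof}

\section{The structure factor}\label{s6}

In this section we prove Theorem \ref{t2}. Lemma \ref{lA2}(i) gives $S(k)\le C$. Together with Lemma \ref{l1}, it also gives $\E_\mu|\cL F_k|^2\le C|\kappa|^4$. Hence $|\kappa|^2=-\E_\mu[\overline{F_k}\cL F_k]\le C|\kappa|^2\sqrt{S(k)}$, that is, $S(k)\ge c$.

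It remains to prove the compressibility formula with a rate. For $a:\T\to\R$ let
\[
\Xi_n(a):=\frac1{n!}\int_{\T^n}e^{\sum_ia(x_i)-H}dx,\qquad \Xi(a):=\sum_{n\ge0}\Xi_n(a).
\]
Adding a particle changes $H$ by at most $K$, so
\begin{equation}\label{ratio}
e^{-K}\int_\T e^a\le\frac{(n+1)\,\Xi_{n+1}(a)}{\Xi_n(a)}\le e^K\int_\T e^a .
\end{equation}
The mean number of particles in the grand canonical ensemble obeys the same two bounds.

Fix $k\ne0$ and let $a_{h,s}(x):=h+s\cos(\kappa\cdot x)$. Cut $\T$ into cubes of side $l$ and a remainder of volume $O(lL^{d-1})$. Discarding, in the integral defining $H$, the points $y$ that lie in the remainder or within distance $1$ of a face changes $H$ by $O(L^d(l^{-1}+l/L))$, and makes $\Xi$ factorize. By the bound on the mean number of particles, freezing $a_{h,s}$ on each cube changes $\log\Xi$ by $O(lL^{d-1})$. Taking $s=0$ and $L\to\infty$, we see that $p$ exists and differs by $O(l^{-1})$ from the pressure of one cube. Taking $l=\sqrt L$, we then get, locally uniformly in $(h,s)$,
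\begin{equation}\label{local}
L^{-d}\log\Xi(a_{h,s})=\bar p(h,s)+O(L^{-1/2}),\qquad \bar p(h,s):=\int_0^1p(h+s\cos2\pi u)\,du .
\end{equation}

Let $\theta_0$ be as in the appendix and suppose $e^h\le\theta_0$. Apply Lemma \ref{lA1} to $n$ copies of the measure $n^{-1}e^hdx$ and to $W(\eta)=H(\eta)-s\,\eta(\T)$, with $s$ complex and $|s|<1$. By \eqref{rj}, each ratio is $1+O(L^d/n)$, so $|\log Z_J(W)|\le CL^d$. As $n\to\infty$, $Z_J(W)\to\exp(-e^hL^d)\,\Xi(h+s)$. By Vitali's theorem, applied as $n\to\infty$ and then as $L\to\infty$, $p$ is analytic on $(-\infty,\log\theta_0)$. It is also convex, with $e^{h-K}\le p'(h)\le e^{h+K}$. So for small $\rho$ there is a unique $h_0$ with $p'(h_0)=\rho$, and $h_0+2<\log\theta_0$.

Given $0<s\le\frac12$, choose $h\in[h_0-s,h_0+s]$ with $\partial_h\bar p(h,s)=\rho$. This is possible because $p'$ is increasing. By \eqref{local}, the number $n$ of particles in the ensemble with field $a_{h,s}$ satisfies
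\[
\log\E\,e^{\pm u(n-\rho L^d)}\le CL^d(u^2+L^{-1/2}),\qquad 0<u\le\tfrac12 .
\]
Taking $u=L^{-1/4}$, we find that $|n-N|\le CL^{d-1/4}$ with probability at least $\frac12$. In this range the ratios $\Xi_{n+1}/\Xi_n$ are bounded above and below, by \eqref{ratio}. Hence $\log\Xi_N(a_{h,s})=\log\Xi(a_{h,s})+O(L^{d-1/4})$. The same holds for $a_{h_0,0}$. Subtracting,
\[
L^{-d}\log\E_\mu e^{s\sqrt N\Re F_k}=\bar p(h,s)-p(h_0)-(h-h_0)\rho+O(L^{-1/4}).
\]
By Taylor's formula, the main term on the right is $\frac12p''(h_0)\big((h-h_0)^2+\frac12s^2\big)+O(s^3)$. Our choice of $h$ minimizes it, so it is at most its value at $h=h_0$. It therefore equals $\frac14p''(h_0)s^2+O(s^3)$. By Lemma \ref{lA2}(i), the left side is $\frac14NL^{-d}S(k)s^2+O(s^3)$. The choice $s=L^{-1/12}$ gives
\[
\rho\,S(k)=p''(h_0)+O(L^{-1/12}).
\]
In particular $p''(h_0)>0$. Thus $P$ is differentiable at $\rho$, with $P'(\rho)=p'(h_0)/p''(h_0)=\rho/p''(h_0)>0$. This proves Theorem \ref{t2}.

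\appendix

\section{Estimates on the partition function}

Let $W$ be a complex function of configurations in $\T$ with $W(\varnothing)=0$. Put
\[
D^+_xW(\eta):=W(\eta+\delta_x)-W(\eta),\qquad \|W\|:=\sup_{x,\eta}|D^+_xW(\eta)| .
\]
Note that $|W(\eta)|\le\|W\|\,\eta(\T)$. We say that $W$ is \emph{$r$-local} if $D^+_xW(\eta)$ depends only on the particles of $\eta$ in $B(x,r)$. The statistic $\sum_ib(x_i)$ is $r$-local for every $r$ and has norm $\sup|b|$. If $g_y$ depends only on the particles in $B(y,r)$ and $|g_y|\le1$, then $\int b(y)(g_y-g_y(\varnothing))\,dy$ is $2r$-local and has norm at most $2|B_r|\,\|b\|_\infty$. In particular $H$ is $2$-local, and $\|H\|\le K-1$ with $K=2A|B_1|+1$.

We call $W$ \emph{admissible} if it is $8$-local, $\|W\|\le K$ and $|\Im D^+_xW|\le1$. In that case $W^\xi:=W(\xi+\cdot)-W(\xi)$ is admissible for every configuration $\xi$. Define $\theta_0>0$ by
\[
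\exp\big(16e^{2K}|B_8|\theta_0\big)=1+\tfrac14e^{-2K}.
\]
We assume that $3\rho\le\theta_0$. A finite family $(\nu_j)_{j\in J}$ of sub-probability measures on $\T$ is \emph{dilute} if $\sum_j\nu_j\le\theta_0\,dx$. Place particle $j$ according to $\nu_j$, leaving it out with probability $1-\nu_j(\T)$, independently for each $j$. For $I\subset J$, let $\eta_I$ be the configuration formed by the particles in $I$. Set
\[
Z_J(W):=\E\,e^{-W(\eta_J)},\qquad \langle g\rangle_J:=\E\big[g(\eta_J)e^{-W(\eta_J)}\big]/Z_J(W).
\]
The next lemma is an induction of Kirkwood--Salsburg type; compare \cite[Chapter 4]{Ruelle}.

\begin{lemma}\label{lA1}
Let $W$ be admissible and $(\nu_j)_{j\in J}$ dilute. Then $Z_J(W)\ne0$, and for each $j\in J$ the ratio $r_j:=Z_J(W)/Z_{J\setminus j}(W)$ satisfies $\Re r_j\ge\frac14e^{-K}$ and $|r_j|\le2e^K$. If $|g|\le1$ and $g$ depends only on the particles in some ball of radius $8$, then $|\langle g\rangle_J-g(\varnothing)|\le\frac14e^{-2K}$.
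\end{lemma}

\begin{proof}
We argue by induction on $|J|$, for all admissible $W$ at once. The case $J=\varnothing$ is trivial. We have
\begin{equation}\label{rj}
r_j=1-\nu_j(\T)+\int\langle e^{-D^+_xW}\rangle_{J\setminus j}\,\nu_j(dx).
\end{equation}
By induction, the integrand is within $\frac14e^{-K}$ of $e^{-D^+_xW(\varnothing)}$. The latter has real part at least $e^{-K}\cos1$ and modulus at most $e^K$. This proves the bounds on $r_j$, and so $Z_J(W)\neq0$.

For $I\subset J$ and $y\in\T^I$ let
\[
\omega_I(y):=\E\exp\Big(-W\Big(\sum_{i\in I}\delta_{y_i}+\eta_{J\setminus I}\Big)\Big)\Big/Z_J(W).
\]
Then $\omega_{\{j\}}(y)=\langle e^{-D^+_yW}\rangle_{J\setminus j}/r_j$ has modulus at most $8e^{2K}$. For $j\in I$, $\omega_I(y)$ is the product of $\omega_{\{j\}}(y_j)$ and the quantity $\omega_{I\setminus j}$ associated with $W^{\delta_{y_j}}$ and $J\setminus j$. Iterating, $|\omega_I|\le(8e^{2K})^{|I|}$.

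By inclusion--exclusion, $g(\eta_J)=\sum_{I\subset J}\hat g_I$, where $\hat g_I:=\sum_{I'\subset I}(-1)^{|I\setminus I'|}g(\eta_{I'})$. We have $|\hat g_I|\le2^{|I|}$, and $\hat g_I=0$ unless all particles of $I$ are present and lie in the ball $B$ on which $g$ depends. Therefore
\[
|\langle g\rangle_J-g(\varnothing)|\le\sum_{I\ne\varnothing}(16e^{2K})^{|I|}\prod_{i\in I}\nu_i(B)\le\exp\big(16e^{2K}|B_8|\theta_0\big)-1 .\qedhere
\]
\end{proof}

We define $\log Z_J(W)$ by adding the particles one at a time and summing the principal logarithms of the ratios. It is analytic in $W$ and bounded by $C|J|$. It does not depend on the order of the particles, because it is real for real $W$ and the admissible functions form a convex set.

\begin{lemma}\label{lA2}
Let $\nu_1,\dots,\nu_n$ be a dilute family of probability measures, let $\xi$ be a configuration, and let $\mu'\propto e^{-H^\xi}\bigotimes_j\nu_j$.
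\begin{itemize}
\item[(i)] Let $G$ be real and $8$-local with $\|G\|\le1$, and let $\Psi(s):=\log\E_{\mu'}e^{sG}$. Then $|\Psi''|+|\Psi'''|\le Cn$ on $[-\frac12,\frac12]$, and $\Psi(s)-s\Psi'(0)\le Cns^2$ for all real $s$.
\item[(ii)] Let $\gamma_x:=\exp(-D^+_xH^\xi)$. For every real $b\in L^2(\T)$,
\[
\log\E_{\mu'}\exp\int b(x)\big(\gamma_x-\E_{\mu'}\gamma_x\big)\,dx\le C\|b\|_{L^2}^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $H^\xi-sG$ is admissible for complex $|s|\le1$. So $\Psi$ is analytic and bounded by $Cn$ on the unit disc, and Cauchy's estimates apply. This also gives the last bound for $|s|\le\frac12$. For $|s|>\frac12$ it follows from $|G|\le n$.

(ii) Let $G_b:=\int b(x)(\gamma_x-\gamma_x(\varnothing))\,dx$. It is $4$-local, and there is $c>0$ such that $\|b\|_\infty\le c$ implies $\|G_b\|\le\frac12$. Take two such functions $b,b'$, and $t\in[0,1]$. By Lemma \ref{lA1}, the mean $\langle\gamma_x\rangle$ for $W=H^\xi-tG_b-sG_{b'}$ is analytic in $s$ and bounded by $2e^K$ for $|s|\le1$. Let $\Cov_t$ denote covariance under the measure proportional to $e^{tG_b}\mu'$. Differentiating at $s=0$, we get $|\Cov_t(\gamma_x,G_{b'})|\le2e^K$. Since $b'$ is arbitrary, $\sup_x\int|\Cov_t(\gamma_x,\gamma_y)|\,dy\le C$. By Schur's test, $\Cov_t(G_b,G_b)\le C\|b\|_{L^2}^2$. Integrating twice in $t$ proves the claim when $\|b\|_\infty\le c$. In general, the set $\{|b|>c\}$ contributes at most $e^Kc^{-1}\|b\|_{L^2}^2$ to the exponent.
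\end{proof}

The last lemma concerns the measures $\nu_z$ of Section \ref{s4}. For integers $0\le n_z\le2N/M+1$, the family made of $n_z$ copies of each $\nu_z$ is dilute. We write $Z(n;W)$ and $\langle\cdot\rangle_n$ for the corresponding partition function and mean. Let $n^0_z:=\lfloor N/M\rfloor$, let $\mathbf e_z$ be the unit vectors, and put
\[
r_z(n;W):=\frac{Z(n+\mathbf e_z;W)}{Z(n;W)},\qquad a_z(W):=\log r_z(n^0;W).
\]

\begin{lemma}\label{lA3}
Let $W=H-G$, where $G$ is complex and $4$-local with $\|G\|\le\frac12$. Then $|a_z(W)|\le C$, and for every good $n$,
\[
\Big|\log Z(n;W)-\log Z(n^0;W)-\sum_za_z(W)(n_z-n_z^0)\Big|\le CM\Big(1+\frac{V^2}N\Big).
\]
\end{lemma}

\begin{proof}
The first bound is in Lemma \ref{lA1}. For the second, let
\[
G_z(\eta):=\int\big(e^{-D^+_xW(\eta)}-e^{-D^+_xW(\varnothing)}\big)\,\nu_z(dx).
\]
This function is $8$-local, and $\|G_z\|\le CM/L^d$. By \eqref{rj},
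\[
r_z(n+\mathbf e_{z'};W)-r_z(n;W)=\langle G_z\rangle_{n+\mathbf e_{z'}}-\langle G_z\rangle_n=\frac d{ds}\log r_{z'}(n;W-sG_z)\Big|_{s=0}.
\]
The function $W-sG_z$ is admissible for $|s|\,\|G_z\|\le\frac12$. By Lemma \ref{lA1} and Cauchy's estimate, the right side is $O(M/L^d)$. Since $\Re r_z\ge\frac14e^{-K}$, all second differences of $n\mapsto\log Z(n;W)$ are $O(M/L^d)$.

Join $n^0$ to $n$ by a lattice path that is monotone in each coordinate. It has at most $V+M$ steps. Summing along it bounds the left side of the claim by $CM(V+M)^2/L^d$. This suffices, because $M^2\le N\le L^d$.
\end{proof}

\end{document}
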